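\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\partial}
\newcommand{\les}{\leqslant}
\newcommand{\g}{\geqslant}
\newcommand{\lesa}{\lesssim}
\newcommand{\loc}{\mathrm{loc}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title[Soliton Resolution for CSD]{Soliton Resolution for the Equivariant Chern-Simons-Dirac System in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the asymptotic behaviour of equivariant $H^1$ solutions to the Chern-Simons-Dirac system on $\RR^{1+2}$, with no restriction on their size. For every mass, a solution which blows up in finite time splits in $L^2$ into exactly one collapsing vortex and a fixed remainder. In the massless case, a global solution splits into a free wave and at most one vortex. Both decompositions hold in continuous time and in every equivariance class.
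\end{abstract}

\maketitle

\section{Introduction}

The Chern-Simons-Dirac (CSD) system describes planar fermions which carry magnetic flux in proportion to their charge \cite{CKP,LB}. Huh \cite{Huh2010} introduced a version on $\RR^{1+1}$ as a simplified model. Bournaveas, Candy, and Machihara \cite{BCM} proved that this model is globally well-posed for spinors of finite charge, see also \cite{MO}. In one dimension the charge is subcritical. In the plane it is critical, so it may concentrate, and there are static solutions at every scale.

This article concerns large solutions of the planar system
\begin{equation}\label{CSD}\tag{CSD}
\begin{split}
 i\gamma^\mu D_\mu\psi&=m\psi\\
 \p_\mu A_\nu-\p_\nu A_\mu&=\epsilon_{\mu\nu\rho}\,\psi^\dagger\gamma^0\gamma^\rho\psi
\end{split}
\end{equation}
with $\psi(0)=f$. Here $\psi$ takes values in $\mathbb{C}^2$, the $A_\mu$ are real, $D_\mu=\p_\mu-iA_\mu$, $\epsilon_{012}=1$, and $m\in\RR$. In terms of the Pauli matrices, $\gamma^0=\sigma^3$ and $\gamma^0\gamma^j=\sigma^j$. Any other nonzero coupling constant reduces to this one by a reflection and a constant rescaling of $\psi$.

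We impose the Coulomb gauge, in which each $A_\mu$ is a sum of convolutions of the current with the kernels $x_j/|x|^2$. Then $\|A_\mu\|_{L^\infty}+\|\nabla A_\mu\|_{L^4}\lesa\|\psi\|_{H^1}^2$, and the nonlinearity is locally Lipschitz on $H^1$. So each $f\in H^1$ gives a unique maximal solution $\psi\in C([0,T),H^1)$, whose $H^1$ norm is unbounded if $T<\infty$. The charge $\|\psi(t)\|_{L^2}^2$ is conserved.

For $n\in\ZZ$ we call a spinor \emph{$n$-equivariant} if, in polar coordinates, it has the form
\begin{equation}\label{ansatz}
 \psi=r^{-\frac12}\big(F(r)e^{in\theta},\,G(r)e^{i(n+1)\theta}\big).
\end{equation}
The flow preserves this class. For $n\g0$ it contains the vortices
$$Q_{\lambda,\vartheta}=\frac{e^{i\vartheta}}{\lambda}\Big(q\Big(\frac r\lambda\Big)e^{in\theta},\,0\Big),\qquad q(r)=\frac{2(n+1)r^n}{1+r^{2n+2}},$$
whose profile is that of Jackiw and Pi \cite{JP}, see \cite{CKP,LB} for the Dirac setting. They have charge $4\pi(n+1)$, and $e^{-imt}Q_{\lambda,\vartheta}$ solves \eqref{CSD}.

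Previous work on the Cauchy problem for \eqref{CSD} is local in time or concerns small data. After the first results of Huh \cite{Huh2007}, local well-posedness in $H^s$, $s>\frac14$, was proved in \cite{HO,BCM2}, and the preprint \cite{AO} addresses $s>0$. Chae and Oh \cite{CO} obtained global existence and decay for small, smooth, localised data in the massive case. The long time behaviour in the Coulomb gauge is listed as open in \cite{LY}. For Dirac equations with local nonlinearities, see \cite{HMM} on the decay of small equivariant solutions, and \cite{CHN} on large solutions near the non-relativistic limit.

For large data one expects \emph{soliton resolution}: every solution should separate into modulated solitons and radiation. This is known for radial energy critical waves \cite{DKM} and for equivariant wave maps \cite{DKMM,JL}. The closest result to ours is due to Kim, Kwon, and Oh \cite{KKO}. They treat the equivariant self-dual Chern-Simons-Schr\"odinger equation, which has the same vortices, and also find at most one of them. Their proof rests on a non-negative energy which vanishes only on vortices. The energy of \eqref{CSD} is unbounded in both directions, and we make no use of it. Our main result is as follows.

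\begin{theorem}\label{thm main}
Let $n\in\ZZ$ and $m\in\RR$, let $f\in H^1$ be $n$-equivariant, and let $\psi\in C([0,T),H^1)$ be the maximal solution to \eqref{CSD}.
\begin{enumerate}
\item If $T<\infty$, then $n\g0$ and there exist $\psi^*\in L^2$, $\vartheta(t)\in\RR$, and $0<\lambda(t)=o(T-t)$ such that
$$\lim_{t\to T}\big\|\psi(t)-Q_{\lambda(t),\vartheta(t)}-\psi^*\big\|_{L^2}=0.$$
\item If $T=\infty$ and $m=0$, then there is a solution $\psi^*\in C(\RR,L^2)$ of $\gamma^\mu\p_\mu\psi^*=0$ with the following property. Either $\|\psi(t)-\psi^*(t)\|_{L^2}\to0$, or $n\g0$ and there exist $\vartheta(t)\in\RR$ and $0<\lambda(t)=o(t)$ such that
$$\lim_{t\to\infty}\big\|\psi(t)-Q_{\lambda(t),\vartheta(t)}-\psi^*(t)\big\|_{L^2}=0.$$
\end{enumerate}
Whenever a vortex is present, $\|f\|_{L^2}^2=4\pi(n+1)+\|\psi^*\|_{L^2}^2$.
\end{theorem}

\begin{remark}
The limits are taken over all times, not only along a sequence, and no weighted norm of $f$ is needed. Although the gauge field has long range, $\psi^*$ requires no phase correction. We do not treat global solutions with $m\neq0$, or data without symmetry.
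\end{remark}

\begin{remark}
Each alternative can occur. The vortices themselves illustrate (ii). For $m=0$ and $n\g1$, conformal inversion of a vortex gives the solution
$$(t^2-r^2)^{-\frac32}\,q\Big(\frac{r}{t^2-r^2}\Big)\big(|t|e^{in\theta},\,-re^{i(n+1)\theta}\big),\qquad r<-t,$$
extended by zero, for which $\lambda=t^2$ and $\psi^*=0$. This is the analogue of the familiar pseudoconformal solution in the Schr\"odinger case \cite{KKO}, and we mention it only as an example.
\end{remark}

The charge identity gives large data scattering whenever a vortex is unavailable.

\begin{corollary}\label{cor scattering}
Let $m=0$, and assume that $n<0$ or $\|f\|_{L^2}^2<4\pi(n+1)$. Then the solution in Theorem \ref{thm main} is global and scatters in $L^2$ to a free wave.
\end{corollary}

Under the ansatz \eqref{ansatz}, the system resembles the model of \cite{BCM}, with the mass replaced by $k/r$, where $k$ records the enclosed flux. We estimate the spinor along null rays by the method of Delgado \cite{Delgado}, as used in \cite{Candy,BCM}. This shows that all limits of the solution at small scales are non-radiative.

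The plan of reducing soliton resolution to a classification of non-radiative solutions is due to Duyckaerts, Kenig, and Merle \cite{DKM}. As for wave equations in high dimensions \cite{CDKM}, when $n\g1$ the linear equation at infinity has non-radiative solutions which grow polynomially in time. They correspond to a vortex which expands slowly, and the main difficulty is to exclude this. We show that the scale of any non-radiative solution is $o(|t|)$, while near a vortex a virial identity makes the power $\frac23$ of the scale asymptotically convex. These two facts force the scale to be bounded.

The article is organised as follows. Section \ref{sec estimates} contains the basic estimates and extracts the radiation. In Section \ref{sec resolution} we reduce Theorem \ref{thm main} to a rigidity theorem and a continuation criterion. These are proved in Sections \ref{sec rigidity} and \ref{sec global} respectively. A regularity lemma is left to the appendix.

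\subsection*{Notation}
We write $a\lesa b$ for $a\les Cb$. Let $\HH=\RR\times(0,\infty)$. The two \emph{rays} and the \emph{wedge} issuing from $z=(t,r)\in\HH$ are
$$z_\pm(s)=(t\pm s,r+s),\quad s\g0,\qquad\qquad W(z)=\{(t',r'):r'\g r+|t'-t|\}.$$
Lebesgue norms on the half line are taken with respect to $dr$.

\section{Estimates}\label{sec estimates}

Put $k_0=n+\frac12$. For an equivariant solution the gauge field has the form $A\,dt+(k_0-k)\,d\theta$, where $A$ and $k$ depend on $(t,r)$ and $k(t,0)=k_0$. With $u=(F,G)$ and $D=\p_t-iA$, the system \eqref{CSD} becomes
\begin{equation}\label{system}
\begin{gathered}
 DF+\p_rG+\frac krG=-imF,\qquad DG+\p_rF-\frac krF=imG,\\
 \p_rk=-|u|^2,\qquad \p_tk=2\Re(\overline FG),\qquad A=\int_r^\infty\frac2{r'}\Im(\overline FG)\,dr'.
\end{gathered}
\end{equation}
In particular $k$ is bounded and $|A|\lesa r^{-1}$. The components $u_\pm=(F\pm G)/\sqrt2$ satisfy
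\begin{equation}\label{null}
 (D\pm\p_r)u_\pm=\Big(\pm\frac kr-im\Big)u_\mp,\qquad \frac{d}{ds}k(z_\pm(s))=-2|u_\mp(z_\pm(s))|^2 .
\end{equation}
Thus $k\les k(z)$ on $W(z)$. If $|k|+|m|r\les K$ along a ray, then since $A$ is real,
\begin{equation}\label{ray}
\begin{split}
 \big||u_\pm(z)|-|u_\pm(z_\pm(s))|\big|&\les K\int_0^s\frac{|u_\mp(z_\pm(s'))|}{r+s'}\,ds'\\
 &\les K\Big(\frac1{2r}-\frac1{2(r+s)}\Big)^{\frac12}\big(k(z)-k(z_\pm(s))\big)^{\frac12}.
\end{split}
\end{equation}

From now on $\psi$ is the solution in Theorem \ref{thm main}, and $m=0$ if $T=\infty$. We fix $K$ with $|k|+|m|r\les K$ for $r\les T+1$. Let $\ell(t)=T-t$ if $T<\infty$, and $\ell(t)=t$ if $T=\infty$.

Define $h_-(\xi)=|u_-(0,\xi)|$. If $T<\infty$, let $h_+(\xi)$ and $k^+(\xi)$ be the values of $|u_+|$ and $k$ where the line $t-r=\xi$ meets $t+r=T$. If $T=\infty$, let them be the limits along this line as $r\to\infty$. By \eqref{ray} the limit of $|u_+|$ exists locally uniformly in $\xi$. In both cases \eqref{null} gives $(k^+)'=h_+^2$. Hence $h_\pm\in L^2$, and the limit
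$$k_*=\lim_{\xi\to T}k^+(\xi)\les k_0$$
exists. In the cone $r<\ell(t)$ we have
\begin{equation}\label{pointwise}
 k(t,r)\g k^+(t-r),\qquad |u_\pm(t,r)|\les h_\pm(t\mp r)+Cr^{-\frac12}.
\end{equation}
When $T=\infty$ these bounds hold everywhere. The first lemma shows that no charge remains at the self-similar scale.

\begin{lemma}\label{lem selfsimilar}
For each $0<c<1$ we have $k(t,c\ell(t))\to k_*$ as $t\to T$.
\end{lemma}

\begin{proof}
Use the coordinates $\xi=t-r$ and $\zeta=t+r$, and let $Z=k-k^+(\xi)\g0$. By \eqref{null} and \eqref{ray},
$$\p_\xi Z=|u_+|^2-h_+^2\les h_+^2+2K^2\Big(\frac1{\zeta-\xi}-\frac1{T-\xi}\Big)Z.$$
If $(\xi,\zeta)$ lies on $r=c\ell(t)$ and $0\les\xi_0<\xi$, then Gronwall's inequality gives
$$Z(\xi,\zeta)\les\Big(\frac{1+c}{2c}\Big)^{2K^2}\Big(Z(\xi_0,\zeta)+\int_{\xi_0}^Th_+^2\Big).$$
Let $t\to T$, so that $Z(\xi_0,\zeta)\to0$, and then let $\xi_0\to T$.
\end{proof}

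\begin{lemma}\label{lem radiation}
There is $\psi^*$, a fixed element of $L^2$ if $T<\infty$ and a free wave if $T=\infty$, such that as $t\to T$
$$\|\psi(t)-\psi^*\|_{L^2(r>\ell(t)/2)}+\|\psi^*\|_{L^2(r<\ell(t)/2)}\to0.$$
If $T<\infty$, then also $\lim_{\rho\to0}\lim_{t\to T}k(t,\rho)=k_*$.
\end{lemma}

\begin{proof}
Let $T<\infty$. The coefficients in \eqref{null} are bounded away from $r=0$. So $\psi(t)$ converges in $L^2(r>\rho)$, for each $\rho>0$, to some $\psi^*\in L^2$, and $k(T,\rho)=\lim_{t\to T}k(t,\rho)$ exists. By \eqref{null}, $k(T,\rho)\les k^+(T-\rho)\les k_*$. Conversely, if $t+r>T$ then $k(t,r)\les k(T,t+r-T)\les k(T,0+)$, and so $k^+\les k(T,0+)$ by continuity. Thus $k(T,0+)=k_*$. By Lemma \ref{lem selfsimilar}, the integral of $|u|^2$ over $\ell(t)/2<r<\rho$ tends to $k_*-k(T,\rho)$, which is small with $\rho$. This proves the lemma for $T<\infty$.

Let $T=\infty$ and fix $\xi_0>0$. Along the line $t=\xi_0+br$, $0\les b<1$, we have
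$$-\frac{dk}{dr}=(1-b)|u_+|^2+(1+b)|u_-|^2\g2\sqrt{1-b^2}\,|u_+u_-|.$$
Integrating in $r$ and $b$ shows that $r^{-1}|u_+u_-|$ is integrable over $\{0<t-\xi_0<r\}$. Since $|\p_rA|\les2r^{-1}|u_+u_-|$, it follows that $\int_{t_0}^\infty|A(t,t-\xi)|\,dt\to0$ as $t_0\to\infty$, uniformly for $|\xi|\les\xi_0$. With \eqref{null} and the second inequality in \eqref{ray}, this shows that $u_+(t,t-\xi)$ converges in $L^2_\loc(d\xi)$ to some $h\in L^2(\RR)$. Also $u_-(t,t-\xi)\to0$ in $L^2_\loc(d\xi)$ by \eqref{pointwise}.

The integral of $|u|^2$ over $r>t+\xi_0$ is at most its initial value. Its integral over $t/2<r<t-\xi_0$ tends to $k_*-k^+(\xi_0)$. Both are small for large $\xi_0$, so
$$(u_+,u_-)-(h(t-r),0)\to0\quad\text{in }L^2(r>t/2).$$
It remains to find a free wave with the same asymptotics. By density we may assume that $h=H'$ with $H\in C_0^\infty$. Then $\big(H'(t-r),-\frac{k_0}{2r}H(t-r)\big)$ solves the free equation, which is \eqref{null} with $k=k_0$ and $A=0$, up to an error of size $O(t^{-2})$ in $L^2$. Duhamel's formula gives the required wave.
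\end{proof}

We also need two estimates for scalar wave equations. Let $w$ be a smooth solution of
\begin{equation}\label{wave}
 D^2w-\p_r^2w+r^{-2}Vw=r^{-2}E
\end{equation}
on $W(z)$ with $V$ real, and suppose that $w$, $Dw$, and $\p_rw$ tend to zero as $r\to\infty$. Put $U=|V+ir^2\p_rA|$. Since $(D\mp\p_r)(D\pm\p_r)=D^2-\p_r^2\pm i\p_rA$, integration along rays gives
\begin{align}
 |(D\pm\p_r)w(z)|&\les\int_0^\infty\frac{(U|w|+|E|)(z_\mp(s))}{(r+s)^2}\,ds,\label{wave1}\\
 |w(z)|&\les\frac12\iint_{W(z)}\frac{U|w|+|E|}{r'^2}\,dt'dr'.\label{wave2}
\end{align}
For $\alpha>0$ we have
\begin{equation}\label{kernel}
 \frac12\iint_{W(z)}r'^{-2-\alpha}\,dt'dr'=\frac{r^{-\alpha}}{\alpha(\alpha+1)}.
\end{equation}
Consequently, on a wedge,
\begin{equation}\label{vanish}
 E=0,\quad|w|\lesa r^{-\alpha},\quad\sup U<\alpha(\alpha+1)\qquad\Longrightarrow\qquad w=0.
\end{equation}

\begin{lemma}\label{lem polynomial}
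Let $\OO$ be $\HH$ or $\{r>|t|\}$, and let $\nu\in\RR$. Suppose that $\p_t^2w-\p_r^2w+\nu(\nu+1)r^{-2}w=0$ on $\OO$, and that $|w|\lesa r^{-\frac14}$ on each wedge $W(z)$, $z\in\OO$. Then $w$ is a finite linear combination of terms $t^ir^b(\log r)^l$, with integers $i,l\g0$ and $b\in\pm\nu+\ZZ$.
\end{lemma}

\begin{proof}
Mollify $w$ in $t$. All its time derivatives are then $O(r^{-\frac14})$ on wedges. So are their first derivatives in $r$, by the equation and interpolation. Repeated use of \eqref{wave1} gives $\p_t^dw=O(r^{-\frac14-d})$. By \eqref{vanish}, $\p_t^dw=0$ for some $d$ depending only on $\nu$. Removing the mollifier, we get $w=\sum_{i<d}t^iw_i(r)$, where
$$w_i''-\nu(\nu+1)r^{-2}w_i=(i+2)(i+1)w_{i+2}.$$
We solve these Euler equations in descending order.
\end{proof}

\section{Soliton Resolution}\label{sec resolution}

We call $(u,k)$ \emph{non-radiative} if it is a distributional solution of \eqref{system} on $\HH$ with $m=0$, and both $k$ and $r|u|^2$ are bounded. No condition is imposed at $r=0$. As $|\p_tk|\lesa r^{-1}$, the number
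$$\kappa=\lim_{r\to\infty}k(t,r)$$
does not depend on $t$. The \emph{rescaling} of $(u,k)$ at $(t_0,r_0)$ is $(r_0^{1/2}u,k)(t_0+r_0t,r_0r)$. Limits of rescalings are taken in $L^2_\loc$ for $u$, and locally uniformly for $k$.

For $\mu>0$, a \emph{$\mu$-vortex} is a static solution with $G=0$ and
$$k=-\tfrac12-\mu\tanh\big(\mu\log(r/\lambda)\big).$$
Here $k$ decreases from $\mu-\frac12$ to $\kappa=-\mu-\frac12$, and $F$ is determined up to a constant phase. The $(n+1)$-vortices are exactly the $Q_{\lambda,\vartheta}$. Theorem \ref{thm main} will follow from the next two results.

\begin{theorem}\label{thm rigidity}
Let $(u,k)$ be non-radiative with $u\neq0$, and put $\mu=-\kappa-\frac12$.
\begin{enumerate}
\item We have $\mu>0$, and some $\mu$-vortex is a limit of rescalings of $(u,k)$.
\item Suppose also that $\mu$ is an integer, that $k\les\mu-\frac12$, and that $k(t,0+)=\mu-\frac12$ whenever $k(t,0+)>-\frac12$. Then $(u,k)$ is a $\mu$-vortex.
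\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop continuation}
If $T<\infty$, then $k_*<k_0$.
\end{proposition}

Their proofs are postponed to Sections \ref{sec rigidity} and \ref{sec global}. To apply them we need compactness, which comes from the transversality of the two families of rays.

\begin{lemma}\label{lem compact}
Let $\OO\subset\HH$ be open. Let $v^j$ be bounded in $L^2_\loc(\OO)$ and, on each compact set for large $j$, solve
$$(\p_t-iA^j\pm\p_r)v^j_\pm=(\pm k^j/r-im_j)v^j_\mp$$
with real $A^j$, $k^j$, $m_j$. Assume that $m_j\to0$, that $k^j$ converges locally uniformly, and that $A^j$ is bounded in $L^\infty_\loc$. Assume also that either $A^j\to0$ locally uniformly, or $\p_rA^j$ is bounded in $L^2_\loc$. Then a subsequence converges weakly to a solution $v$ of the limiting equation.

Suppose in addition that, for a given sign, $|v^j_\pm|\les e_j+B$, where $e_j\to0$ in $L^2_\loc$ and $B$ is continuous. Suppose that for each $z\in\OO$ the ray $z_\pm$ stays in $\OO$, and that $B\to0$ along it. Then $v^j_\pm\to v_\pm$ in $L^2_\loc(\OO)$.
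\end{lemma}

\begin{proof}
We use the following case of the div-curl lemma \cite{Murat}. If $f_j\rightharpoonup f$ and $g_j\rightharpoonup g$ in $L^2_\loc$, and $Xf_j$, $Yg_j$ are bounded in $L^2_\loc$ for independent constant vector fields $X$, $Y$, then $f_jg_j\to fg$ in distributions. This lets us pass to the limit in $A^jv^j_\pm$ and in $v^j_+\overline{v^j_-}$, and the first claim follows. Now
$$(\p_t\pm\p_r)|v^j_\pm|^2=2\Re\big((\pm k^j/r-im_j)v^j_\mp\overline{v^j_\pm}\big),$$
and $v$ satisfies the limiting identity. So the weak limit of $|v^j_\pm|^2-|v_\pm|^2$ is constant along the rays $z_\pm$. It lies between $0$ and $B^2$, and hence vanishes.
\end{proof}

Let $t_j\to T$ and $r_j=o(\ell(t_j))$, and let $(u^j,k^j)$ be the rescalings of our solution at $(t_j,r_j)$. By \eqref{pointwise},
$$|u^j_\pm|\les h^j_\pm(t\mp r)+Cr^{-\frac12},\qquad h^j_\pm\to0\text{ in }L^2_\loc(\RR).$$
Hence $u^j_+u^j_-$, and therefore $\p_rA^j$, is bounded in $L^2_\loc$. By \eqref{null}, the increment of $k^j$ on a null segment in a compact set is at most $o(1)$ plus a multiple of its length. So a subsequence of $k^j$ converges locally uniformly, and Lemma \ref{lem compact} gives $u^j\to u$ in $L^2_\loc(\HH)$. The formula for $A$ passes to the limit because $|A^j|\lesa r^{-1}$. The limit is thus non-radiative. By \eqref{null} we also have $u^j(0)\to u(0)$ in $L^2_\loc(0,\infty)$.

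Let $\LL$ be the set of all limits obtained in this way. It is invariant under rescaling and, by a diagonal argument, closed under limits. Its elements satisfy $k_*\les k\les k_0$. The next lemma prevents the charge from spreading thinly over many scales, where $\LL$ would not detect it.

\begin{lemma}\label{lem neck}
Let $t_j\to T$, and let $J\subset(k_*,k_0)$ be a compact interval of positive length. Along a subsequence there are $r_j=o(\ell(t_j))$ with $k(t_j,r_j)\in J$, such that the rescalings at $(t_j,r_j)$ converge to an element of $\LL$ with $u\neq0$.
\end{lemma}

\begin{proof}
After shrinking $J$, its distance from $\frac12+\ZZ$ exceeds some $\delta\in(0,\frac12)$. For dyadic $\rho$ put
$$a_j(\rho)=k(t_j,\rho)-k(t_j,2\rho),\qquad b_j(\rho)=\int_{\rho\les|\xi-t_j|\les2\rho}(h_+^2+h_-^2)\,d\xi,$$
except that $b_j(\rho)=0$ for $\rho>\ell(t_j)/4$. Then $\sum a_j\lesa1$, and $H_j=j^{-1}+\sum b_j\to0$. Let $\mathcal D_j$ be the set of dyadic $\rho$ for which $k(t_j,[\rho,2\rho])$ meets $J$. Then $\sum_{\mathcal D_j}a_j\g|J|$, and $\max\mathcal D_j=o(\ell(t_j))$ by Lemma \ref{lem selfsimilar}. There is $\rho_j\in\mathcal D_j$ with
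\begin{equation}\label{envelope}
 \sum_\rho\min\Big\{\frac\rho{\rho_j},\frac{\rho_j}\rho\Big\}^\delta\Big(a_j(\rho)+\frac{b_j(\rho)}{H_j}\Big)\lesa\epsilon_j:=a_j(\rho_j),
\end{equation}
because the sum of the left side over all $\rho_j$ is bounded. Choose $r_j\in[\rho_j,2\rho_j]$ with $k(t_j,r_j)\in J$, and rescale at $(t_j,r_j)$. If $\epsilon_j\not\to0$, we obtain a nonzero limit.

Suppose that $\epsilon_j\to0$, and consider $v^j=\epsilon_j^{-1/2}u^j$ on $\OO=\{r>|t|\}$. If $(t,r)\in\OO$ and $(t',r')\in W(t,r)$, then monotonicity and \eqref{envelope} give
$$k^j(t,r)-k^j(t',r')\les k^j(0,r-|t|)-k^j(0,2r')\lesa\epsilon_j\big((r-|t|)^{-\delta}+r'^\delta\big).$$
Thus, along a subsequence, $k^j\to\kappa_1\in J$ and $A^j\to0$ locally uniformly on $\OO$. We apply the first inequality in \eqref{ray}, with Cauchy-Schwarz on each dyadic piece of the ray, to get
$$|v^j_\pm|\les\epsilon_j^{-\frac12}h^j_\pm(t\mp r)+Cr^{-\frac12}\big((r-|t|)^{-\frac\delta2}+r^{\frac\delta2}\big).$$
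The first term tends to zero in $L^2_\loc(\OO)$ by \eqref{envelope}. By Lemma \ref{lem compact}, $v^j$ converges strongly to a solution $v$ of the Dirac equation with $k=\kappa_1$ and $A=m=0$. We have $v\neq0$, since monotonicity gives
$$\int_{1/2-|t|}^{2+|t|}|v^j(t,r)|^2\,dr\g1\qquad\text{for }|t|\les\tfrac18.$$
The components $F$ and $G$ of $v$ satisfy the hypotheses of Lemma \ref{lem polynomial} with $\nu=-\kappa_1$ and $\nu=\kappa_1$. On each line $t=cr$, $|c|<1$, they are therefore finite sums of terms $r^b(\log r)^l$ with $|b+\frac12|>\delta$. They are also $O(r^{-\frac12}(r^{-\frac\delta2}+r^{\frac\delta2}))$ for all $r>0$. Hence $v=0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main} and Corollary \ref{cor scattering}]
If $k_*=k_0$, then $T=\infty$ by Proposition \ref{prop continuation}. The charge in $r<t/2$ tends to zero by Lemma \ref{lem selfsimilar}, and Lemma \ref{lem radiation} gives scattering. So we assume $k_*<k_0$.

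We claim that every element of $\LL$ satisfies
\begin{equation}\label{axis}
 k(t,0+)>-\tfrac12\quad\Longrightarrow\quad k(t,0+)=k_0.
\end{equation}
We may take $t=0$. Let the element arise from $(t_j,r_j)$, and suppose that $\kappa_1=k(0,0+)\in(-\frac12,k_0)$. Apply Lemma \ref{lem neck} with the same times and $J\subset(\kappa_1,k_0)$. The resulting radii are $o(r_j)$, as $k$ is monotone in $r$. Monotonicity also shows that the resulting nonzero limit has $\kappa\g\kappa_1>-\frac12$. This contradicts Theorem \ref{thm rigidity}(i), and \eqref{axis} follows.

Now take any element of $\LL$ with $u\neq0$. Such elements exist by Lemma \ref{lem neck}. By Theorem \ref{thm rigidity}(i), $\LL$ contains a $\mu$-vortex, where $\mu=-\kappa-\frac12>0$. Applying \eqref{axis} to this vortex gives $\mu=n+1$, so $n\g0$. By \eqref{axis} and Theorem \ref{thm rigidity}(ii), the element we started with is itself an $(n+1)$-vortex.

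Such a vortex has $k>-1-k_0$, with infimum $-1-k_0$. Hence $k_*\les-1-k_0$, and Lemma \ref{lem neck} rules out strict inequality. By Lemma \ref{lem selfsimilar}, the charge in $r<\ell(t)/2$ tends to $2\pi(k_0-k_*)=4\pi(n+1)$.

Given any $t_j\to T$, Lemma \ref{lem neck} provides a subsequence along which rescalings of $\mathbf 1_{r<\ell(t_j)/2}\,\psi(t_j)$ converge to a vortex in $L^2_\loc(r>0)$. The norms converge too, so the convergence holds in $L^2$. As the sequence was arbitrary,
$$\lim_{t\to T}\ \inf_{\lambda,\vartheta}\big\|\mathbf 1_{r<\ell(t)/2}\,\psi(t)-Q_{\lambda,\vartheta}\big\|_{L^2}=0.$$
Choose approximate minimisers $\lambda(t)$, $\vartheta(t)$. Lemma \ref{lem selfsimilar} forces $\lambda(t)=o(\ell(t))$. Lemma \ref{lem radiation} now gives both decompositions, and the charge identity follows from conservation of charge. Corollary \ref{cor scattering} is then immediate.
\end{proof}

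\section{Rigidity}\label{sec rigidity}

This section is devoted to Theorem \ref{thm rigidity}. All solutions here are non-radiative with $|k|\les K$, and constants may depend on $K$. We begin with a regularity statement, proved in the appendix.

\begin{lemma}\label{lem smooth}
Non-radiative solutions are smooth, and for all $i\g0$
$$r|u|^2\les K^2(k-\kappa),\qquad|\p_{t,r}^iu|\lesa_ir^{-\frac12-i},\qquad|\p_{t,r}^iA|\lesa_ir^{-1-i}.$$
\end{lemma}

So these solutions form a compact family in $C^\infty_\loc(\HH)$. Since $|\p_tk|\les|u|^2$, we also obtain the Harnack inequality
\begin{equation}\label{harnack}
 k(t,r)-\kappa\les e^{K^2|t|/r}\big(k(0,r)-\kappa\big).
\end{equation}

The structural fact we need is that each component solves its own \emph{homogeneous} wave equation. Indeed, \eqref{system} and $[D,\p_r]=i\p_rA$ give
$$D^2G=\Big(\p_r-\frac kr\Big)\Big(\p_r+\frac kr\Big)G+\Big(\frac{\p_tk}r-i\p_rA\Big)F,\qquad\frac{\p_tk}r-i\p_rA=\frac2r\overline FG,$$
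and similarly for $F$. Thus $F$ and $G$ satisfy \eqref{wave} with $E=0$ and
\begin{equation}\label{potentials}
 V_F=k(k-1)-r(|F|^2-|G|^2),\qquad V_G=k(k+1)-r(|F|^2-|G|^2).
\end{equation}
The corresponding functions $U$ are bounded. We call $G$ the \emph{minor} component if $\kappa<0$, and $F$ the minor component if $\kappa\g0$. The other component is \emph{major}.

\begin{lemma}\label{lem static}
Let $u\neq0$. If $F$ or $G$ vanishes on a wedge, then $\mu=-\kappa-\frac12>0$ and $(u,k)$ is a $\mu$-vortex.
\end{lemma}

\begin{proof}
Call this component $w$. For any $t_0$, it vanishes on $W(t_0,R)$ for some $R$. The set $W(t_0,(1-c)R)\setminus W(t_0,R)$ has width at most $2cR$ in $t$. So by \eqref{wave2}, the supremum $M$ of $r^{1/2}|w|$ over $W(t_0,(1-c)R)$ satisfies $M\lesa cM$ for $c\les\frac12$. Fixing a small $c$ and iterating, we find $w=0$ on $\HH$.

Then $A=0$ and the solution is static. If $G=0$, then $r|F|^2+k+k^2$ is constant, and hence
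$$-r\p_rk=(\kappa+\tfrac12)^2-(k+\tfrac12)^2.$$
This has a nonconstant solution decreasing to $\kappa$ only if $\kappa<-\frac12$, and then we get a vortex. If $F=0$, we find $-r\p_rk=(k-\frac12)^2-(\kappa-\frac12)^2$. A nonconstant solution requires $\kappa\g\frac12$. But then $-r\p_rk\g(k-\kappa)^2$, and $k$ cannot be bounded.
\end{proof}

\begin{lemma}\label{lem small kappa}
If $-\frac32\les\kappa<\frac32$, then the minor component vanishes on a wedge.
\end{lemma}

\begin{proof}
On $W(0,R)$, the function $y=k-\kappa$ is uniformly small for large $R$, and $r|u|^2+r^2|\p_rA|\lesa y$. If $|\kappa|<\frac32$, it follows from \eqref{potentials} that $\sup U<\frac34$ for the minor component. So \eqref{vanish} applies with $\alpha=\frac12$.

Let $\kappa=-\frac32$. Then $U=\frac34+O(y)$, and more precisely
$$U\les\tfrac34-2y+r|G|^2+O(y^2).$$
On each time slice of $W(z)$ we have $\int|G|^2dr'\les y(z)$. Hence \eqref{wave2} and Cauchy-Schwarz give
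$$|G(z)|\les\frac{\sup U}2\,y(z)^{\frac12}\int_\RR\big(3(r+|s|)^3\big)^{-\frac12}ds=\frac{2\sup U}{\sqrt3}\Big(\frac{y(z)}r\Big)^{\frac12}.$$
For large $R$ this yields $r|G|^2\les y$, and therefore $U\les\frac34$. By \eqref{wave2} and \eqref{kernel}, the value of $g=r^{1/2}|G|$ at $z$ is now at most an average of $g$ over $W(z)$ with a strictly positive density. By \eqref{harnack}, $g\to0$ as $r\to\infty$ in $W(0,R)$. Evaluating at a maximum point, we conclude that $g=0$ there.
\end{proof}

These two lemmas prove Theorem \ref{thm rigidity} for $-\frac32\les\kappa<\frac32$. From now on $\kappa\g\frac32$ or $\kappa<-\frac32$, and we write $\mu=|\kappa|-\frac12\g1$. The following lemma will be used both at infinity and at the axis.

\begin{lemma}\label{lem decay}
Let $\beta\g0$ and $\nu>\beta+\frac12$. Let $w_j$ be a constant multiple of a component of a non-radiative solution $(u^j,k^j)$. Assume that, locally uniformly, $k^j$ tends to a constant and the potential of $w_j$ tends to $\nu(\nu+1)$. Assume also that for some $L_j\to\infty$,
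$$r^{\frac12}|w_j|\lesa(1+r)^{\frac14}\Big(\frac{1+|t|+r}r\Big)^\beta\qquad\text{for }|t|\les L_j+r.$$
Then $w_j\to0$ locally uniformly.
\end{lemma}

\begin{proof}
By Lemma \ref{lem smooth}, $u^j$ and $A^j$ tend to zero locally uniformly. By \eqref{wave1}, the $w_j$ are locally equicontinuous. Any limit $w$ satisfies the hypotheses of Lemma \ref{lem polynomial} on $\HH$, so it is a polynomial in $t$. Its leading coefficient is a combination of $r^{-\nu}$ and $r^{\nu+1}$. This coefficient is $O(r^{-\frac12-\beta})$ at zero and $O(r^{-\frac14})$ at infinity, and so vanishes.
\end{proof}

\begin{lemma}\label{lem tail}
Let $0<\beta<\mu$. There exist $\epsilon_0\in(0,1)$ and $C$, depending only on $\beta$, $\kappa$, $K$, with the following property. If $\eta>0$ and $k\les\kappa+\epsilon_0$ on $\{r\g1+\eta|t|\}$, then on $\HH$
\begin{equation}\label{tail}
 r^{\frac12}|u|\les C\omega^\beta,\qquad\omega=\frac{1+\eta(|t|+r)}r.
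\end{equation}
\end{lemma}

\begin{proof}
Consider first the major component $w$. If the bound fails, there is a sequence of solutions with $\epsilon_0\to0$ and $M_j=\sup r^{1/2}|w|\omega^{-\beta}\to\infty$. Each $M_j$ is finite, since $\omega\g\eta$. Choose $z_j=(t_j,r_j)$ where half the supremum is exceeded. Then $\omega(z_j)\to0$, and
$$\omega(t_j+r_jt,r_jr)\les\omega(z_j)\,\frac{1+|t|+r}r.$$
Where $\omega\les1$ we have $r\g1+\eta|t|$. So after rescaling at $z_j$, $k$ tends to $\kappa$ and the potential tends to $|\kappa|(|\kappa|+1)$. Normalising $w$ to have modulus one at $(0,1)$ contradicts Lemma \ref{lem decay}.

Since $\omega\les2\omega(z)$ on $W(z)$, \eqref{wave1} now gives $|Dw|\lesa r^{-\frac32}\omega^\beta$. Let $w'$ be the minor component. Where $\omega\les1$, the function $k$ has the sign of $\kappa$, so \eqref{system} gives $\p_r|w'|\g-|Dw|$. Integrating from infinity proves \eqref{tail} there. Where $\omega\g1$, the bound follows from Lemma \ref{lem smooth}.
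\end{proof}

We now fix the parameters. Choose $N_0\g K+2$, depending only on $K$, such that $2U\les N_0(N_0+1)$ for both components. Put
$$\epsilon=\frac1{100N_0},\qquad\beta=\mu-\epsilon,\qquad\alpha=\mu-\tfrac12+\epsilon.$$
Take $\epsilon_0$ from Lemma \ref{lem tail}, decreased so that $\kappa+\epsilon_0<\sup k$. Define
$$\lambda(t)=\inf\{r>0:k(t,r)\les\kappa+\epsilon_0\},\qquad\Lambda(\Theta)=\max_{|t|\les\Theta}\lambda(t).$$
The function $\lambda$ is Lipschitz by \eqref{null}, and is not identically zero. By \eqref{harnack}, $\lambda(t)=o(|t|)$. So we can choose $\Theta_j\g j$ maximising $\Lambda(\Theta)/\Theta$ over $[j,\infty)$.

Rescale the solution at $(0,\Lambda(\Theta_j))$, and put $\eta=\Lambda(\Theta_j)/\Theta_j\to0$ and $R=1/\eta$. We suppress the index $j$, so that $(u,k)$ and $\lambda$ now refer to the rescaled solution, and $o(1)$ refers to $j\to\infty$. Then
\begin{equation}\label{peak}
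 \lambda(t)\les\max\{1,\eta|t|\},\qquad k(0,R)=\kappa+o(1),\qquad k(t_j,1)=\kappa+\epsilon_0
\end{equation}
for some $|t_j|\les R$. In particular \eqref{tail} holds.

Fix $S\g2$ and let $\Omega=\{|t|\les2SR+r\}$. This set contains the wedge of each of its points. Constants may depend on $S$ unless we say otherwise. On $\Omega$,
\begin{equation}\label{on Omega}
 r^{\frac12}|u|\lesa(r^{-1}+\eta)^\beta,\qquad k-\kappa\lesa r^{-2\beta}+o(1).
\end{equation}
The second bound follows from \eqref{harnack} for $r\g R$, and by integrating the square of the first for $r\les R$. Define
$$p_N(r)=\begin{cases}r^{-N}&r\les1,\\ r^{-\alpha}&1\les r\les R,\\ R^{\frac12-\alpha}r^{-\frac12}&r\g R.\end{cases}$$

\begin{lemma}\label{lem volterra}
Let $w$ be the minor component, and let $v=w$ or $v=Dw$. Suppose that $v$ solves \eqref{wave} with the potential of $w$. Let $N\g N_0$, and assume that $|E|\les Bp_N$ on $\Omega$ and $|v|\les Bp_N$ on $\Omega\cap\{r\g R\}$. Then for large $j$,
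$$|v|+r|Dv|+r|\p_rv|\lesa Bp_N\qquad\text{on }\Omega.$$
\end{lemma}

\begin{proof}
The potential of $w$ at $k=\kappa$, $u=0$ is $(\mu-\frac12)(\mu+\frac12)<\alpha(\alpha+1)$. By \eqref{on Omega} there are fixed $R_0\g1$ and $c>0$ with $U\les(1-c)\alpha(\alpha+1)$ on $\Omega\cap\{r\g R_0\}$. Let $M$ be the supremum of $r^\alpha|v|$ over $\Omega\cap\{R_0\les r\les R\}$. Then \eqref{wave2} and \eqref{kernel} give $M\les(1-c)M+CB$. Next let $M'$ be the supremum of $r^N|v|$ over $\Omega\cap\{r\les R_0\}$, which is finite by Lemma \ref{lem smooth}. In the same way $M'\les\frac12M'+CB$. The derivatives are bounded using \eqref{wave1}.
\end{proof}

Since $\beta+\frac12-\alpha=1-2\epsilon$, Lemma \ref{lem volterra} and \eqref{on Omega} give
\begin{equation}\label{minor}
 |w|+r|Dw|+r|\p_rw|\lesa\eta^{1-2\epsilon}p_{N_0}\qquad\text{on }\Omega.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm rigidity}(i)]
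Translate in time by any sequence $t_0=t_0(j)$ with $|t_0|\les SR$, and pass to a convergent subsequence. By \eqref{on Omega} the limit has the same $\kappa$, and by \eqref{minor} its minor component vanishes. By Lemma \ref{lem static}, it is either a $\mu$-vortex, or has $u=0$ and $k=\kappa$. For $t_0=t_j$ the second case is excluded by \eqref{peak}. Hence $\kappa<0$, and the limit is a $\mu$-vortex.
\end{proof}

For the rest of the section we assume the hypotheses of (ii). Thus $\mu\g2$, $\beta>1$, $\alpha>\frac32$, and the minor component is $G$. We write $k_0=\mu-\frac12$. The next lemma supplies the sign in the virial identity. It expresses that $G$ nearly lies in the kernel of
$$L=\p_r-\frac{k+1}r.$$
Factorisations through such first order operators go back to \cite{RS} for wave maps, and to \cite{KKO2} in Chern-Simons theory.

\begin{lemma}\label{lem key}
Suppose that $|t_0|\les SR$, and that the translates by $t_0=t_0(j)$ converge to a vortex. Then
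$$\int_0^R(2k+3)|G|^2(t_0,r)\,dr=o(\eta^2).$$
\end{lemma}

\begin{proof}
We first show that $LG$ is much smaller than $G$. The function $DG$ solves \eqref{wave} with potential $V_G$ and
$$E=ir^2(\p_r^2A)G+2ir^2(\p_rA)\p_rG-(\p_tV_G)G.$$
Let $\Gamma=|G|+r|DG|+r|\p_rG|$. By \eqref{system}, $r|DF|\lesa\Gamma$. With Lemma \ref{lem smooth}, this gives
$$r^2|\p_r^2A|+r|\p_rA|+|\p_tV_G|\lesa r^{-\frac12}\Gamma.$$
Put $N=3N_0$. By \eqref{minor}, $|E|\lesa r^{-\frac12}\Gamma^2\lesa\eta^{2-4\epsilon}p_N$, and $|DG|\lesa\eta^{2-2\epsilon}p_N$ for $r\g R$. So Lemma \ref{lem volterra} gives $r|D^2G|\lesa\eta^{2-4\epsilon}p_N$. The wave equation for $G$ can be written as
$$\Big(\p_r+\frac{k+1}r\Big)LG=D^2G+\frac2r|G|^2G,$$
and the right side is $O(\eta^{2-4\epsilon}p_N/r)$. We integrate inwards from infinity. We use $k+1\les0$ outside a fixed radius, and $|k+1|\les K+1<N$ inside it. The result is
\begin{equation}\label{LG}
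 |LG|\lesa\eta^{2-4\epsilon}p_N\qquad\text{on }\Omega.
\end{equation}

These bounds degenerate at the axis. There we claim that, for large $j$,
\begin{equation}\label{inner}
 r^{\frac12}|G(t_0,r)|\lesa\eta^{1-2\epsilon}r^{\frac14},\qquad r\les1.
\end{equation}
Write $\tau=t-t_0$. For fixed $r$, \eqref{minor} gives $|\p_tk|\lesa\eta^{1-2\epsilon}$ on $|\tau|\les\eta^{-3/4}$. So $k(t,r)$ converges to its value for the vortex, uniformly on this time interval. As $k\les k_0$ and $k$ is monotone in $r$, we deduce that
\begin{equation}\label{near axis}
 k\to k_0\quad\text{as }j\to\infty\text{ and }r\to0,\quad\text{uniformly for }|\tau|\les\eta^{-\frac34}.
\end{equation}
If \eqref{inner} fails, then along a subsequence there are $\varsigma_j>0$ such that
$$M_j=\sup_{\tau\in\RR,\ r\les1}\frac{r^{1/2}|G|}{X}\to\infty,\qquad X=\varsigma_j+\eta^{1-2\epsilon}r^{\frac14}+\eta^{\frac32}\tau^2.$$
Choose $(\tau_j,r_j)$ where half of $M_j$ is exceeded, and let $X_j=X(\tau_j,r_j)$. Since $r^{1/2}|G|$ is bounded, $\tau_j=o(\eta^{-3/4})$. Then \eqref{minor} shows that $r_j\to0$. For $|\tau-\tau_j|\les r_j^{1/2}+r$ we have
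$$r^{\frac12}|G|\lesa M_jX_j\,(1+r/r_j)^{\frac14}.$$
This follows from the definition of $M_j$ when $r\les1$, and from \eqref{minor} when $r\g1$. Rescale at this point and normalise $G$. By \eqref{near axis}, Lemma \ref{lem decay} applies with $\beta=0$, $\nu=k_0$, and $L_j=r_j^{-1/2}$. This is a contradiction, and \eqref{inner} follows.

Finally, integrate the identity
$$\p_r(r|G|^2)=(2k+3)|G|^2+2r\Re(\overline G\,LG)$$
from $r_1=\eta^{10\epsilon}$ to $R$. By \eqref{inner}, the boundary term at $r_1$ and the omitted integral over $(0,r_1)$ are $O(\eta^{2+\epsilon})$. The boundary term at $R$ is $O(\eta^{2\beta})$. By \eqref{minor}, \eqref{LG}, and $\alpha>\frac32$, the last term contributes $O(\eta^{3-6\epsilon}r_1^{-2N})$. This is $o(\eta^2)$ by the choice of $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm rigidity}(ii)]
If $\Lambda$ is bounded, the scales $\Lambda(\Theta_j)$ have a positive finite limit. Then \eqref{minor} shows that $G=0$ for the original solution, and Lemma \ref{lem static} completes the proof. So we assume that $\Lambda$ is unbounded, and derive a contradiction.

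Let $\chi$ be a smooth cutoff with $0\les\chi\les1$, equal to one on $[0,1]$ and zero on $[2,\infty)$. Put $\phi=r^2\chi(r/R)$ and
$$I(t)=\frac12\int_0^\infty\phi|u|^2\,dr.$$
By \eqref{tail} and Lemma \ref{lem smooth},
\begin{equation}\label{I growth}
 I(t)\les C(1+\eta|t|)^2,\qquad\text{with $C$ independent of $S$.}
\end{equation}
Suppose that the translates by some $|t_0|\les SR$ converge. By \eqref{on Omega} and dominated convergence, $I(t_0)$ tends to $\frac12\int r^2|u|^2dr$ evaluated on the limit. Recall that this limit is zero or a vortex. After passing to a subsequence, we thus have $I(t_j)\g c_0>0$, with $c_0$ independent of $S$. On the other hand, $\lambda(0)\to0$ because $\Lambda$ is unbounded. So no limit at $t_0=0$ is a vortex, and $I(0)\to0$.

From \eqref{system} we have $\p_t^2k=\p_r^2k+\frac{2k}r(|F|^2-|G|^2)$. Hence $I'$ is Lipschitz, and almost everywhere
$$I'=\int\phi'\,\Re(\overline FG)\,dr,\qquad I''=\int\Big(\frac{\phi''}2|u|^2+\frac{\phi'}rk\big(|F|^2-|G|^2\big)\Big)dr.$$
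To justify the second formula, cut off $\phi'$ at $r=\rho$. The error is $O(\int_0^{2\rho}|u|^2dr)$, which tends to zero boundedly.

Fix $\delta>0$, and take any times $|t_0|\les SR$ at which these formulas hold and $I(t_0)\g\delta$. Every limit of the translates is a vortex. So for large $j$ we have $k(t_0,0+)>-\frac12$, and by hypothesis $k(t_0,0+)=k_0$. Consequently
$$\int_0^R(1+2k)|u|^2dr=\big(k_0-k(t_0,R)\big)\big(k(t_0,R)-\kappa\big)\g0.$$
Moreover $\int_R^{2R}|u|^2dr\lesa\eta^{2\beta}=o(\eta^2)$. By Lemma \ref{lem key}, at time $t_0$
$$I''\g-4\int_0^Rk|G|^2dr-o(\eta^2)=6\int_0^R|G|^2dr-o(\eta^2).$$
Cauchy-Schwarz gives $|I'|\les\big(8I\int_0^R|G|^2dr\big)^{1/2}+o(\eta)$. Therefore
$$II''-\tfrac23(I')^2\g-o(\eta^2).$$

As the times were arbitrary, $(I^{1/3})''\g-o(\eta^2)$ uniformly on $\{|t|\les SR,\ I>\delta\}$. In other words, $\max\{I,\delta\}^{1/3}$ becomes convex on $[-SR,SR]$ after adding $o(\eta^2)t^2$. We compare its value at $t_j$ with its values at $0$ and $\pm SR$. By \eqref{I growth},
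$$c_0^{\frac13}\les\delta^{\frac13}+CS^{-\frac13}+o(1),$$
with $C$ independent of $S$. This is false for small $\delta$ and large $S$.
\end{proof}

\section{Global Existence}\label{sec global}

It remains to prove Proposition \ref{prop continuation}, which says that a solution continues unless charge concentrates. We first improve the absence of concentration to a power bound, and then control the $H^1$ norm.

\begin{proof}[Proof of Proposition \ref{prop continuation}]
Suppose that $T<\infty$ and $k_*=k_0$. Put $a=k_0-k=\int_0^r|u|^2dr'$. By Lemma \ref{lem radiation}, $a(t,r)\to0$ as $(t,r)\to(T,0)$. We claim that
\begin{equation}\label{morrey}
 a(t,r)\lesa r^{\frac34},\qquad0\les t<T,\quad r>0.
\end{equation}
Let $M_j$ be the supremum of $r^{-3/4}a$ over $t\les T-1/j$. It is finite because $a\lesa r\|\psi\|_{L^4}^2$. Suppose that $M_j\to\infty$, and choose $(t_j,r_j)$ where half of $M_j$ is exceeded. Then $t_j\to T$, $r_j\to0$, and $\epsilon_j=a(t_j,r_j)\to0$.

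Rescale at $(t_j,r_j)$ and put $v^j=\epsilon_j^{-1/2}u^j$. For $t\les0$ we have $\int_0^r|v^j|^2dr'\les2r^{3/4}$. Hence $k^j\to k_0$ and $A^j\to0$ locally uniformly. The function $h_-$ is bounded, by the radial Sobolev inequality. So \eqref{null} and \eqref{ray}, applied on dyadic pieces of the ray $z_-$, give
$$|v^j_-|\les C(r_j/\epsilon_j)^{\frac12}+Cr^{-\frac18},\qquad r\les r_j^{-1},$$
where $r_j/\epsilon_j\les2r_j^{1/4}/M_j\to0$. By Lemma \ref{lem compact}, $v^j$ converges weakly on $\{t<0\}$ to a solution $v$ of the free equation, and $v^j_-$ converges strongly.

For $0<\tau<1$, \eqref{null} shows that $1\les\int_0^{1+\tau}|v^j(-\tau)|^2dr$. It also shows that this integral equals $2\int|v^j_-|^2ds$, taken along the outgoing segment from the axis to $(-\tau,1+\tau)$. We integrate in $\tau$, and use the pointwise bound near $r=0$, to conclude that $v_-\neq0$.

We now test $v$ against the free solutions $\varphi$ with components
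$$(F,G)=\int_\RR e^{-it\tau}r^{\frac12}\big(J_n(r\tau),\,iJ_{n+1}(r\tau)\big)g(\tau)\,d\tau,\qquad g\in C_0^\infty(\RR\setminus\{0\}).$$
The pairing $\langle v(t),\varphi(t)\rangle$ is constant in $t$. Indeed $|\varphi|\lesa r^{1/2}$, so a cutoff at $r=\rho$ produces an error $O(\rho^{3/8})$. The expansion of the Bessel functions at infinity and integration by parts in $\tau$ give, for $t\les-1$,
$$|\varphi_-|+|t||\varphi_+|\lesa(1+|t+r|)^{-10}.$$
Since $|v_-|\lesa r^{-1/8}$ and $\int_0^r|v|^2dr'\lesa r^{3/4}$, the pairing tends to zero as $t\to-\infty$. So it vanishes for every $g$. This means that the spinor on $\RR^2$ corresponding to $v(t)$ has Fourier transform supported at the origin. It is thus a polynomial, and the growth bound forces $v=0$. This contradiction proves \eqref{morrey}.

Write the Dirac equation as $\p_t\psi+\sigma^j\p_j\psi=\mathcal N$. In the variables $(F,G)$,
$$\mathcal N=\big(i(A-m)F+\tfrac arG,\ i(A+m)G-\tfrac arF\big).$$
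By \eqref{morrey}, $|A|+a/r\lesa r^{-1/4}$, and $\mathcal N$ is bounded in $L^2$. Let $\Delta$ denote the difference between times $t+h$ and $t$, and let $\varpi=1+r^{-1/5}$. We claim that
\begin{equation}\label{difference}
 \|\varpi^{-1}\Delta\mathcal N\|_{L^2}\lesa\|\varpi\Delta\psi\|_{L^2}.
\end{equation}
This is clear when $\Delta$ falls on $F$ or $G$. For the remaining terms we use
$$|\Delta A|+\frac{|\Delta a|}r\lesa\int_0^\infty\frac{(|u(t)|+|u(t+h)|)|\Delta u|}{\max\{r,r'\}}\,dr'.$$
Decompose dyadically in $r$ and $r'$, and apply \eqref{morrey} and Cauchy-Schwarz. The constant in \eqref{difference} is then bounded by
$$\sum_{\rho,\rho'\in2^\ZZ}\frac{(\min\{1,\rho\}\min\{1,\rho'\})^{\frac38+\frac15}}{\max\{\rho,\rho'\}},$$
which is finite since $\frac38+\frac15>\frac12$.

The free Dirac group $\mathcal U(t)$ obeys the local energy estimate
$$\|\mathcal U(t)g\|_{L^2(\RR\times\{r<\rho\})}\lesa\rho^{\frac12}\|g\|_{L^2},$$
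by Plancherel's theorem in $t$ and the trace estimate of \cite{AH}. Interpolating with conservation of charge and summing over $\rho\les1$ gives $\|\varpi\,\mathcal U(t)g\|_{L^4_tL^2_x}\lesa\|g\|_{L^2}$ on time intervals of length at most one. By duality and the Christ-Kiselev lemma \cite{CK}, the Duhamel operator maps $\varpi L^{4/3}_tL^2_x$ into $L^\infty_tL^2_x\cap\varpi^{-1}L^4_tL^2_x$. With \eqref{difference}, we obtain on $[t_0,T-h)$
$$\|\Delta\psi\|_{L^\infty_tL^2_x}+\|\varpi\Delta\psi\|_{L^4_tL^2_x}\lesa\|\Delta\psi(t_0)\|_{L^2}+(T-t_0)^{\frac12}\|\varpi\Delta\psi\|_{L^4_tL^2_x}.$$
The last norm is finite by \eqref{morrey}. We fix $t_0$ close to $T$ to absorb it, divide by $h$, and let $h\to0$. Thus $\p_t\psi$ is bounded in $L^2$ on $[t_0,T)$. By the equation so is $\nabla\psi$, which contradicts the maximality of $T$.
\end{proof}

\section*{Appendix - Proof of Lemma \ref{lem smooth}}

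We show by induction that $|\p_r^iu|\lesa r^{-\frac12-i}$, with constants depending on $K$ and $\sup r|u|^2$. Assume this for all orders up to $i$. Then $|\p_r^lk|\lesa r^{-l}$ and $|\p_r^lA|\lesa r^{-1-l}$ for $l\les i+1$. Put $\Phi=\frac kru_-$, so that $(D+\p_r)u_+=\Phi$. By \eqref{null},
$$(\p_t-\p_r)\Phi=\frac{2|u_+|^2}ru_-+\frac k{r^2}u_-+\frac kr\Big(\sqrt{-1}\,Au_--\frac kru_+\Big).$$
The right side contains no derivatives, and hence $(\p_t-\p_r)\p_r^i\Phi=O(r^{-\frac52-i})$.

Let $\mathcal M_h$ denote the average over $[r,r+h]$, so that $\p_r\mathcal M_h$ is a difference quotient, and set
$$Y=2\p_r\mathcal M_h\p_r^iu_+-\mathcal M_h\p_r^i\Phi.$$
We apply $D+\p_r$ and use $2\p_r-(\p_t+\p_r)=-(\p_t-\p_r)$. The only other terms are $A\mathcal M_h\p_r^i\Phi$ and commutators with $A$, and these involve at most $i$ derivatives of $u$. Therefore
$$(D+\p_r)Y=O(r^{-\frac52-i}),$$
uniformly in $h$. For fixed $h$ we have $Y\to0$ as $r\to\infty$. Integrating along almost every ray $z_+$ gives $Y=O(r^{-\frac32-i})$. Letting $h\to0$ bounds $\p_r^{i+1}u_+$. The argument for $u_-$ is the same, and the induction is complete.

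The time derivatives of $u$, $k$, and $A$ are now bounded using \eqref{system}. Finally, letting $s\to\infty$ in \eqref{ray} gives $2r|u_\pm|^2\les K^2(k-\kappa)$. This is the first claim of the lemma, and it shows that all the constants depend only on $K$. \qed

\end{document}
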